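# Grassmann stochastic quantization in the supercritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract**

We construct a non-Gaussian continuum limit for a scaling-supercritical singular SPDE. The equation is the Langevin dynamics of a Grassmann $\Psi^4$ model with kinetic term $|\nabla|^\sigma$ in dimension $d\leqslant 3$, driven by space-time white noise, with $\varepsilon=2\sigma-d$ small and negative. After renormalization of the mass, the coupling and the mobility, all multi-time moments of the stationary solution converge as the ultraviolet and volume cutoffs are removed. The limit is scale invariant, with an anomalous dynamical exponent $z=\sigma-c\varepsilon^2+o(\varepsilon^2)$ and an explicit $c>0$. The strong solutions themselves diverge in every twisted non-commutative $L^p$ space. For small positive $\varepsilon$ the same proof gives dynamical scaling at a fixed point of Wilson–Fisher type.

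# Table of contents

1. Introduction
2. The regularized dynamics
3. Effective potentials
4. The renormalization map
5. Removal of the cutoffs

Appendix A. Second-order coefficients

# 1 Introduction

A rigorous stochastic quantization of Euclidean fermions was set up in [ABDG22], where Grassmann fields are realized as bounded operators. Renormalized products are no longer bounded, and two frameworks have been proposed to accommodate them. Chandra–Hairer–Peev [CHP23, CHP25] localize the algebra and obtain a local solution theory for subcritical equations. De Vecchi–Fresta–Gordina–Gubinelli [DFGG23] introduce twisted spaces $\mathbb L^p$, in which moments can be computed, and solve in the weak sense a $\Psi^4_2$ equation with smoothed noise. Stochastic equations in a scale parameter, rather than in Langevin time, cover the subcritical regime [DFG22] and the critical Gross–Neveu model [Duc24].

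The static theory goes further. Gawędzki–Kupiainen [GK85] constructed a perturbatively non-renormalizable fermionic model by means of a non-Gaussian ultraviolet fixed point. Giuliani–Mastropietro–Rychkov [GMR21], see also [GMRS24], obtained such a fixed point for long-range symplectic fermions. These are the works closest to the present one, which asks whether stochastic quantization survives in that regime. The Langevin equation of the latter model is

$$Z\partial_t\Psi=-|\nabla|^\sigma\Psi-\nu\Psi-\lambda(\Psi\cdot\Psi)\Psi+\sqrt{2Z}\,\dot X,\qquad x\in\mathbb R^d, \tag{1.1}$$

where $\dot X$ is a Grassmann space-time white noise with $N$ components. It is subcritical if $\varepsilon:=2\sigma-d>0$ and supercritical if $\varepsilon<0$.

Outside the subcritical regime, non-Gaussian limits are rare even for commuting fields. The limits surveyed in [CT24] are Gaussian, and so are the fluctuations of the weakly coupled four-dimensional Anderson model [GR26, DS26]. The stochastic heat flow [CSZ23] is non-Gaussian, but it comes from a linear equation at the critical dimension. Convex integration gives infinitely many non-Gaussian solutions of some supercritical equations [HZZ22], without selecting one as the limit of a given regularization. On the other hand, the physics literature predicts that a Langevin dynamics at an interacting fixed point is scale invariant with a new exponent $z$, see [HHM72] and, for long-range models, [CGL+99].

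The main obstacle to proving this for (1.1) is the choice of a scale decomposition. A cutoff in frequency breaks causality. It also leaves the singularity of $|k|^\sigma$ in the single-scale propagators, which then decay too slowly for mass renormalization. A cutoff in momentum alone leaves them discontinuous in time. We instead modify the dispersion relation at small momenta, as is customary in the functional renormalization group [CC06]. Every intermediate model is then a reversible Langevin equation, and the difference of two such propagators gains one time derivative. This is enough, provided the quadratic part of the effective potential is resummed and the other kernels are allowed half a time derivative. The remaining tools are classical: the response field of [MSR73, Jan76] and the determinant bounds of [Les87, PS08].

The results, stated precisely in Theorem 2.1, hold for small $\varepsilon\neq0$ of either sign.

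a) We define a renormalization map for the dynamics (1.1) on a Banach space and construct a non-Gaussian fixed point (Section 4).

b) With three constants suitably tuned, all multi-time moments of the stationary regularized solution converge as both cutoffs are removed. The limit is non-Gaussian and invariant under Euclidean motions and all dilations (Section 5).

c) Time scales with an anomalous exponent $z<\sigma$, which we compute to order $\varepsilon^2$ (Appendix A).

d) The covariance between the solution and its driving noise diverges as a power of the cutoff. The convergence therefore cannot hold in any $\mathbb L^p$ (Section 5.2).

To our knowledge, this is the first non-Gaussian continuum limit of a supercritical stochastic quantization equation. The result is restricted to small $|\varepsilon|$ and to tuned couplings. The limit is described by its moments, and we do not write a closed equation for it.

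# 2 The regularized dynamics

## 2.1 Setting and main result

Fix $d\in\{1,2,3\}$ and an even $N\geqslant4$ with $N\neq8$. Set $\sigma=(d+\varepsilon)/2$ and $\Delta=(d-\sigma)/2$, so that $d-2\Delta=\sigma$ and $d-4\Delta=\varepsilon$.

Let $\Omega$ be the standard symplectic $N\times N$ matrix and $\psi\cdot\psi':=\sum\Omega_{ab}\psi_a\psi'_b$. This product is symmetric on odd elements. Sources take values in the odd part of an auxiliary finite-dimensional Grassmann algebra and anticommute with the fields. A Gaussian field has covariance $a$ if the expectation of $\exp\int j\cdot\psi$ is $\exp\frac12\int j\cdot aj$. With these conventions, formulas look as they do for commuting vector fields, except that a closed index loop gives $-N$.

Let $\chi(k)$ be smooth, real and radial, equal to $1$ for $|k|\leqslant2$ and to $0$ for $|k|\geqslant4$. Put $\chi_\Lambda=\chi(\cdot/\Lambda)$. Fields on the torus $\mathbb T_\ell$ of side $\ell$ are antiperiodic, with momenta $k\in\frac{2\pi}\ell(\mathbb Z+\frac12)^d$, and we retain the finitely many modes $|k|<4\Lambda$. Let $X$ be a Grassmann Brownian motion with covariance $t$ on these modes, realized as in [DFGG23, Section 3.2] with a fixed modular parameter. With $U(\psi)=\frac\nu2\psi\cdot\psi+\frac\lambda4(\psi\cdot\psi)^2$, consider

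$$Z\,\mathrm d\Psi_t=-\big[|\nabla|^\sigma\Psi_t+\chi_\Lambda U'(\chi_\Lambda\Psi_t)\big]\mathrm dt+\sqrt{2Z}\,\mathrm dX_t. \tag{2.1}$$

Every bounded initial condition gives a unique global strong solution [ABDG22], [DFGG23, Theorem 4.51]. By Berezin integration by parts, the Gibbs law

$$\mu(\cdot)=\Xi^{-1}\int(\cdot)\exp\Big(-\int_{\mathbb T_\ell}\big[\tfrac12\psi\cdot|\nabla|^\sigma\psi+U(\chi_\Lambda\psi)\big]\Big)\mathrm d\psi$$

is invariant whenever the normalization $\Xi$ is non-zero.

This law can be realized by bounded operators in a faithful state. Represent the $m$ generators by $Ra_i^*$ on the Fock space over $\mathbb C^m$ and take the density matrix $2^{-m}(1+T+T^*)$, where $T=\sum_{I\neq\emptyset}(2/R)^{|I|}\mu(\psi_I)(a_I^*)^*$. It is positive definite for large $R$. We take this initial condition, independent of $X$ as in [DFGG23, Lemma 3.10].

Let $\mathcal S_0$ be the space of $\mathbb C^N$-valued Schwartz functions with compactly supported Fourier transform. Write $\Psi_t(f)=\int_{\mathbb R^d}f\cdot\Psi_t$ and

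$$S_{\Lambda,\ell}(t,f):=\omega\big(\Psi_{t_1}(f_1)\cdots\Psi_{t_q}(f_q)\big),\qquad f_i\in\mathcal S_0,$$

extended to all real times by stationarity. Finally, set $f^M:=M^{\Delta-d}f(\cdot/M)$ and

$$\mathsf k_d:=\frac{|S^{d-1}|}{(2\pi)^d},\qquad \mathsf b_d:=\int_{\mathbb R^d}\Big(\int \mathrm e^{\mathrm ikx}\,\frac{\mathrm e^{-|k|^{d/2}}}{|k|^{d/2}}\frac{\mathrm dk}{(2\pi)^d}\Big)^3\mathrm dx\in(0,\infty).$$

**Theorem 2.1.** *There is $\varepsilon_0>0$ such that, for $0<|\varepsilon|\leqslant\varepsilon_0$, there exist real numbers $Z_c=1+O(\varepsilon^2)$, $\nu_c=O(\varepsilon)$,*

$$\lambda_c=\frac{\varepsilon}{(8-N)\mathsf k_d}+o(\varepsilon),\qquad z=\sigma-\frac{N-2}{(N-8)^2}\,\frac{d\,\mathsf b_d}{\mathsf k_d^2}\,\varepsilon^2+o(\varepsilon^2), \tag{2.2}$$

*with the following properties. Take $Z=Z_c\Lambda^{\sigma-z}$, $\nu=\nu_c\Lambda^\sigma$ and $\lambda=\lambda_c\Lambda^\varepsilon$ in (2.1).*

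*i. $\Xi\neq0$ for $\Lambda\ell\geqslant1$. For every $q$, the limit $S=\lim_{\Lambda,\ell\to\infty}S_{\Lambda,\ell}$ exists, with no condition on the relative speed of $\Lambda$ and $\ell$. It is continuous in the times and tempered in space.*

*ii. $S$ is invariant under space-time translations, $O(d)$ and $Sp(N)$, and $S(M^zt,f^M)=S(t,f)$ for all $M>0$.*

*iii. The connected equal-time four-point function of $S$ is non-zero. The two-point function is not constant in time, and $z$ is the only exponent for which ii. holds.*

*iv. For some $f,f'\in\mathcal S_0$, the quantity $\Lambda^{(z-\sigma)/2}\omega(\Psi_1(f)X_1(f'))$ has a non-zero limit. In particular $\|\Psi_1(f)\|_{\mathbb L^1}\to\infty$.*

**Remark 2.2.** For $d=2$ the inner integral in $\mathsf b_2$ is $(2\pi)^{-1}(1+|x|^2)^{-1/2}$, and

$$z=\sigma-\frac{2(N-2)}{(N-8)^2}\,\varepsilon^2+o(\varepsilon^2).$$

The model of [DFGG23, Section 5.1] has $N=4$ and $\sigma=2-2\theta$, so its supercritical regime is $\theta>1/2$. As a check on (2.2), the formal choice $d=4$ gives $d\,\mathsf b_d/\mathsf k_d^2=3\log\frac43$. With $N=-n$, this reproduces the value of $z-2+\eta$ found in [HHM72].

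We will repeatedly use an exact scaling. If $\Psi$ solves (2.1), then $M^\Delta\Psi(\tau t,Mx)$ solves it in law after the replacement

$$(\Lambda,\ell,Z,\nu,\lambda)\mapsto(M\Lambda,\ \ell/M,\ \vartheta Z,\ M^\sigma\nu,\ M^\varepsilon\lambda),\qquad\vartheta:=M^\sigma/\tau. \tag{2.3}$$

Thus Theorem 2.1 also describes the large-scale limit of one fixed equation with $\Lambda=1$.

## 2.2 Response functions

Replace $|k|^\sigma$ by an even function $\mathcal E$ of the retained momenta. Let $\Psi^h$ be the solution with an extra force $h\,\mathrm dt$ on the right of (2.1), stationary before the force is switched on. For $J=(h,j)$ set

$$W^{\mathcal E}[J]:=\log\omega\Big(\exp\int j\cdot\Psi^h\Big).$$

The sources are bounded and compactly supported in time, except that $j$ may also contain finitely many Dirac masses in time.

**Lemma 2.3.** *We have:*

*i. Each coefficient of $W^{\mathcal E}[J]$ is an entire function of $(\nu,\lambda,\mathcal E)$ divided by a power of the polynomial $\Xi$.*

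*ii. $W^{\mathcal E}[(h,0)]=0$. The quadratic part of $W^{\mathcal E}$ is $\int j\cdot\mathsf Gh+\frac12\int j\cdot\mathsf Cj$, with scalar convolution kernels satisfying $\partial_t\mathsf C(t)=\mathsf G(-t)-\mathsf G(t)$.*

*iii. The covariance of $\Psi_1$ and $X_1$ is $\sqrt{2Z}\,(\mathsf C(0)-\mathsf C(1))$.*

**Proof.** The generator $\mathcal L$ acts on a finite-dimensional algebra and is affine in the parameters. By the Itô formula [DFGG23, Theorem 4.33], moments are obtained by applying $\mu$ to time integrals of products of operators $\mathrm e^{t\mathcal L}$, fields and derivatives $Z^{-1}\partial_{h(t)}$. The products are finite because $h$ is nilpotent. This proves i.

The first claim of ii. is clear. By symmetry, $\mathsf G$ and $\mathsf C$ are scalar and even in $k$, so $\mathsf C$ is even in $t$. Also $\mathsf G(t)=0$ for $t<0$. For a spatial source $j$ put $\psi_j=\int j\cdot\psi$. Integration by parts gives $\mu((\mathcal L\psi_j)A)=-Z^{-1}\mu(\partial_jA)$. Applying $\mu$ to

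$$\mathcal L(\psi_jA)=(\mathcal L\psi_j)A+\psi_j\mathcal LA+2Z^{-1}\partial_jA$$

then gives $\mu(\psi_j\mathcal LA)=-Z^{-1}\mu(\partial_jA)$. With $A=\mathrm e^{t\mathcal L}\psi_{j'}$ this is $\partial_t\mathsf C=-\mathsf G$ for $t>0$.

Finally, $\sqrt{2/Z}\,X_1=\Psi_1-\Psi_0-\int_0^1(\mathcal L\psi)(\Psi_s)\mathrm ds$. Its covariance with $\Psi_1$ is $\mathsf C(0)-\mathsf C(1)+\int_0^1\mathsf G=2(\mathsf C(0)-\mathsf C(1))$. □

# 3 Effective potentials

In this section we introduce the spaces in which $W$ will be represented and the Gaussian integrations acting on them.

## 3.1 Multipliers and kernels

Let $\mathcal A$ be the convolution algebra of complex measures on $\mathbb R\times\mathbb R^d$ with norm

$$\|a\|=\int \mathrm e^{|t|/2}(1+|x|)^4\,|a|(\mathrm dt,\mathrm dx),$$

and let $\mathcal A^1$ be its ideal of absolutely continuous measures. We identify $a$ with its symbol $a(p,k)=\int\mathrm e^{-pt-\mathrm ikx}a(\mathrm dt,\mathrm dx)$, so that $p$ stands for $\partial_t$.

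The explicit kernels show that $(1\pm p)^{-s}\in\mathcal A$ for $s>0$. They also show that $\phi(k)(1+p)(Zp+\mathcal E)^{-1}\in\mathcal A$ if $\phi\in C_c^\infty$, $\mathcal E\geqslant1$ is smooth and $|Z-1|\leqslant\frac12$, since then $\operatorname{Re}Z^{-1}\geqslant\frac23$. The map $a\mapsto(a-a(0,\cdot))/p$ is bounded on $\mathcal A$ and on $\mathcal A^1$, because $(1-\mathrm e^{-pt})/p=\int_0^t\mathrm e^{-ps}\mathrm ds$.

We work with pairs $\Phi=(\psi,\eta)$, where $\eta$ is the response field, and with the form $\langle\Phi,\Phi'\rangle=\int(\psi\cdot\eta'+\eta\cdot\psi')$. For a symbol even in $k$ put

$$\check a(p,k):=a(-p,k),\qquad a^\sharp:=(\check a-a)/p,\qquad a\Phi:=(a\psi+a^\sharp\eta,\ \check a\eta). \tag{3.1}$$

Since $(ab)^\sharp=ab^\sharp+a^\sharp\check b$, this action is multiplicative. It is symmetric for $\langle\cdot,\cdot\rangle$, and

$$\tfrac12\langle\Phi,a\Phi\rangle=\int\eta\cdot a\psi+\tfrac12\int\eta\cdot a^\sharp\eta.$$

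The relation in Lemma 2.3.ii reads $p\,\mathsf C=p\,\mathsf G^\sharp$.

**Definition 3.1.** *Let $\varphi:=(1+p)^{1/2}\psi$. A potential is an even series $V=\sum_{m\geqslant2}V_m$ in $(\varphi,\eta)$ with translation invariant kernels. We let $\|V_m\|$ be the sum over components of the $L^1$ norms of the kernel, with one point fixed and with weight $w=\mathrm e^{\operatorname{diam}_t/2}(1+\operatorname{diam}_x)^4$. An observable is a series $O=\sum_{m\geqslant0}O_m$, with coefficients in the auxiliary algebra, and $\|O_m\|$ is the unweighted $L^1$ norm in all variables. In both cases $\|\cdot\|_R:=\sum_mR^m\|(\cdot)_m\|$.*

For $a\in\mathcal A$ we have $(1+p)a^\sharp=a^\sharp+\check a-a\in\mathcal A$. Hence (3.1) acts on $(\varphi,\eta)$ by convolutions of norm at most $C\|a\|$. A convolution of norm $c$ in each leg maps the norm $\|\cdot\|_{cR}$ contractively to $\|\cdot\|_R$.

On $\mathbb R\times\mathbb T_\ell$ we use the same norms without spatial weight. Antiperiodization of kernels is denoted by a superscript $\ell$. It is a contraction, and it commutes with multipliers and dilations.

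## 3.2 Gaussian integration

Let $\mathbb E_g$ be defined by $\mathbb E_g\mathrm e^{\langle J,\Phi\rangle}=\mathrm e^{\frac12\langle J,gJ\rangle}$. The contractions $\psi\psi$, $\psi\eta$ and $\eta\eta$ are $g^\sharp$, $g$ and $0$. We define

$$\mathcal I_gV(\Phi):=-\log\mathbb E_g\mathrm e^{-V(\Phi+\cdot)},\qquad \mathcal I'_g(V)O:=\partial_u\mathcal I_g(V+uO)|_{u=0}$$

by their expansions in connected graphs. The constant term is dropped in the first expression and kept in the second.

We call $g$ *regular* if $(1+p)^2g\in\mathcal A$ and $g=0$ for $|k|>k_0$. Its *size* is $\|(1+p)^2g\|+k_0$.

**Lemma 3.2.** *Let $g$ be regular. There is $b\geqslant1$, depending only on a bound for its size, with the following property. For $R\geqslant2b$ and $\|V\|_{4R}\leqslant1$, both expansions converge holomorphically in $(g,V)$, on $\mathbb R^d$ and on every torus, and*

$$\|\mathcal I_gV-V\|_R\leqslant2bR^{-1}\|V\|_{4R},\qquad\|\mathcal I_g'(V)O\|_R\leqslant2\|O\|_{4R}. \tag{3.2}$$

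*For data given on $\mathbb R^d$,*

$$\|\mathcal I_{g^\ell}V^\ell-(\mathcal I_gV)^\ell\|_R\lesssim\ell^{-4}\|V\|_{4R},\qquad\lim_{\ell\to\infty}\|\mathcal I'_{g^\ell}(V^\ell)O^\ell-(\mathcal I'_g(V)O)^\ell\|_R=0. \tag{3.3}$$

*The statements about $\mathcal I_gV$ also hold for $g=\chi^2(Zp+\mathcal E)^{-1}$, with $Z,\mathcal E$ as in Section 3.1 and the kernel set to zero at $t=0$. In that case kernels are taken with respect to $(\psi,\eta)$ and may be measures.*

**Proof.** Write $g=(1+p)^{-2}a$ and $a'=(\frac{1+p}{1-p})^2\check a$. Then $(1+p)^2g^\sharp=(a'-a)/p$, and $a'=a$ at $p=0$. Hence $(1+p)^3g^\sharp\in\mathcal A$. The contractions of $(\varphi,\eta)$ are $(1+p)^{1/2}g$ and $(1+p)^{1/2}(1-p)^{1/2}g^\sharp$. Both lie in $(1+p)^{-3/2}\mathcal A$ and have compact support in $k$.

Each contraction $c$ therefore has a bounded norm in $\mathcal A$ and an integrable Fourier transform. The latter bound is uniform in $\ell$, because there are at most $C(k_0\ell)^d$ momenta with $|k|\leqslant k_0$. On $\mathbb R^d$ we also have $|c(t,x)|\lesssim(1+|x|)^{-4}$.

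We use the Brydges–Battle–Federbush formula [Les87, GMR21]. It writes the connected expectation of $q$ even monomials as a sum over all choices of $q-1$ contractions joining them into a tree. Each term is, up to sign, the product of these contractions times a probability average of $\det(\langle u_i,u_j\rangle c_{ij})$. Here $i,j$ run over the remaining integrated fields, split into the two halves paired by $\Omega$, and the $u_i$ are unit vectors. By Fourier representation and the Gram inequality, a determinant of size $s$ is at most $b^{2s}$. We enlarge $b$ so that also $\|c\|\leqslant b^2$.

There are $(q-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. A leg outside the tree is either external or in the determinant, and so has weight $R+b\leqslant2R$. The weight $w$ is submultiplicative along the tree. The term of order $q\geqslant2$ is therefore bounded by

$$b^{2(q-1)}\sum_{\sum d_i=2(q-1)}\ \prod_{i=1}^q\sum_m\|V_m\|\,d_i\binom m{d_i}(2R)^{m-d_i}\leqslant(b/R)^{2(q-1)}\|V\|_{4R}^q.$$

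The first-order term differs from $V$ by at most $\sum_m\|V_m\|((R+b)^m-R^m)\leqslant bR^{-1}\|V\|_{2R}$. This gives the first bound in (3.2). For the second, root the tree at $O$ and use $\sum_qq4^{1-q}<2$.

For (3.3) we may assume $\ell\geqslant1$. Unfold the tree contractions from the torus to $\mathbb R^d$. The two expansions then differ only in that one determinant contains $c^\ell$ and the other $c$. Since $d<4$,

$$|c^\ell(t,x)-c(t,x)|\lesssim\min\{1,\ell^{-4}(1+|x|)^4\}.$$

Convex combinations of $c$ and $c^\ell$ obey the same Gram bound. The determinants therefore differ by at most $s^2b^{2s-2}\max|c^\ell-c|\leqslant(2b)^{2s}\max|c^\ell-c|$. The preceding count still applies, as $R+2b\leqslant2R$. The spatial weights absorb $(1+|x|)^4$, which gives the first estimate. Dominated convergence gives the second.

In the last case, $g=Z^{-1}\chi^2(1+p)^{-1}+O(|1+p|^{-2})$. Its kernel is $c_0+\mathbf 1_{t>0}c_1$, where $c_0,c_1$ have integrable Fourier transforms. We apply [PS08, Theorem 1.3]: a sum of Gram matrices with constants $\gamma_l$, each possibly multiplied by an order indicator such as $\mathbf 1_{t_i>t_j}$, satisfies the above determinant bound with $b=\sum\gamma_l$. The rest of the proof is unchanged. □

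Quadratic terms need more time derivatives. Let $\mathcal Q:=(1+p)^{3/2}\mathcal A^1$, with $\|Q\|_{\mathcal Q}=\|(1+p)^{-3/2}Q\|$. We write $\mathcal V=(Q,V)$ for $\frac12\langle\Phi,Q\Phi\rangle+V(\Phi)$. If $g$ is regular, then $gQ\in\mathcal A$. When $\|gQ\|<\frac12$, put $B=(1+gQ)^{-1}$. Then $gB$ is regular, and we set

$$\mathcal I_g\mathcal V:=\tfrac12\langle\Phi,BQ\Phi\rangle+(\mathcal I_{gB}V)\circ B,\qquad\mathcal I'_g(\mathcal V)O:=(\mathcal I'_{gB}(V)O)\circ B. \tag{3.4}$$

For small $Q\in(1+p)^{1/2}\mathcal A^1$, this is the previous expansion with the chains of two-leg vertices summed. The space $(1+p)^{1/2}\mathcal A^1$ is dense in $\mathcal Q$. By analyticity and continuity, (3.4) thus inherits the identities that hold graph by graph. We use three of them:

$$\mathcal I_{g+g'}=\mathcal I_{g'}\mathcal I_g,\qquad\mathcal I_g(V\circ a)=(\mathcal I_{a^2g}V)\circ a,\qquad\mathbb E_g[\mathrm e^{\langle F,\cdot\rangle}O]=\mathrm e^{\frac12\langle F,gF\rangle}\mathbb E_g[O(\cdot+gF)]. \tag{3.5}$$

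Beyond finite orders of perturbation theory, the first is needed only for arbitrarily small $g'$.

## 3.3 Generating functionals

We work on a torus and restrict all fields to a band $|k|\leqslant k_0$. Let $G=(Zp+\mathcal E)^{-1}$. For an even function $e(k)$ let $G_e=(Zp+\mathcal E+e)^{-1}$. The difference $G_e-G=-eGG_e$ is regular. With a triple $(G,\mathcal V,O)$ we associate

$$\mathbb W_e[J]:=\tfrac12\langle J,G_eJ\rangle-(\mathcal I_{G_e-G}\mathcal V)(G_eJ),\qquad\mathbb O_e[J]:=(\mathcal I'_{G_e-G}(\mathcal V)O)(G_eJ).$$

**Lemma 3.3.** *For small $e'$ the following hold.*

*i. Let $g=G_e-G$ be in the interior of the domain of (3.4). Then $\mathbb W_{e+e'},\mathbb O_{e+e'}$ are the functionals $\mathbb W_{e'},\mathbb O_{e'}$ of the triple $(G_e,\mathcal I_g\mathcal V,\mathcal I'_g(\mathcal V)O)$.*

*ii. For small $\zeta$ and $A=1+\zeta pG$, the functionals $\mathbb W_{e'},\mathbb O_{e'}$ are unchanged by*

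$$Z\mapsto Z+\zeta,\qquad Q\mapsto A^2Q-\zeta pA,\qquad V\mapsto V\circ A,\qquad O\mapsto O\circ A. \tag{3.6}$$

*iii. We have $\mathbb O_{e'}[J]=\exp(\mathbb W_{e'}[J+F]-\mathbb W_{e'}[J])$ if $O$ is*

$$O_F(\Phi):=\exp\big(\langle F,\Phi\rangle+\tfrac12\langle F,GF\rangle-\mathcal V(\Phi+GF)+\mathcal V(\Phi)\big). \tag{3.7}$$

**Proof.** Claims i. and iii. follow from the first and third identities in (3.5). For ii., put $\mathsf G=G-G^2Q$. For $g=G_e-G$ one finds $1+gQ=(1+e\mathsf G)/(1+eG)$, so that

$$\mathbb W_e[J]=\frac12\Big\langle J,\frac{\mathsf G}{1+e\mathsf G}J\Big\rangle-\big(\mathcal I_{-eG^2/(1+e\mathsf G)}V\big)\Big(\frac G{1+e\mathsf G}J\Big),$$

and likewise for $\mathbb O_e$. The replacement (3.6) sends $G$ to $G/A$ and preserves $\mathsf G$. The claim follows from the second identity in (3.5). □

# 4 The renormalization map

Fix a smooth radial $\rho\geqslant\max(1,|k|)$ with $\rho(0)=1$ and $\rho=|k|$ for $|k|\geqslant2$. Set

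$$E:=\rho^\sigma,\qquad E_M:=M^\sigma E(\cdot/M).$$

We will choose a large $L$, then a large $H$, then $\varepsilon_0$. Throughout, $M\in[L,L^2]$ and $\tau=M^\sigma/\vartheta$, with $\vartheta$ real and $|\vartheta-1|\leqslant\frac18$. We always assume $|\varepsilon|\leqslant10^{-2}$ and $L^{2|\varepsilon|}\leqslant\frac98$.

## 4.1 Scaling

**Definition 4.1.** *Let $\mathcal B$ be the Banach space of $O(d)\times Sp(N)$ invariant pairs $\mathcal V=(Q,V)$ on $\mathbb R\times\mathbb R^d$ such that $Q\in\mathcal Q$, $\partial_pQ(0,0)=0$, and every monomial of $V$ has degree at least four and contains an $\eta$. The norm is $\|\mathcal V\|=H^2\|Q\|_{\mathcal Q}+\|V\|_H$.*

Let $P_2=\int\chi\eta\cdot\chi\psi$ and $P_4=\int(\chi\eta\cdot\chi\psi)(\chi\psi\cdot\chi\psi)$. The $Sp(N)$ invariant tensors of rank four are spanned by products of two $\Omega$'s. After antisymmetrization in three indices they form a line. Hence each $\mathcal V\in\mathcal B$ is uniquely

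$$\mathcal V=\nu P_2+\lambda P_4+K,\qquad K\in\mathcal K,$$

where $\mathcal K$ is the subspace on which $Q(0,0)=0$ and the $\eta\psi^3$ kernel has integral zero. The three projections are bounded uniformly in $H$.

Let $\mathsf D$ be the substitution

$$\psi\mapsto M^{-\Delta}\psi(t/\tau,x/M),\qquad\eta\mapsto M^{-\Delta}\tau^{-1}\eta(t/\tau,x/M).$$

It sends $Q$ to $M^\sigma Q(p/\tau,k/M)$ and $Zp+E$ to $\vartheta Zp+E_M$. Put $\mathsf S\mathcal V:=(\mathsf D\mathcal V)\circ\chi$.

**Lemma 4.2.** *Fix $c\geqslant1$. For $L$ large, with constants independent of $L$ and $H$,*

$$\|\mathsf DQ\|_{\mathcal Q}\lesssim M^\sigma\|Q\|_{\mathcal Q},\qquad\|\mathsf DV\|_{cH}\lesssim\|V\|_H,\qquad\|\mathsf DO\|_{cR}\lesssim M^{-\Delta}\|O\|_R\ \text{ if }O(0)=0.$$

*These bounds also hold on tori. Moreover $\mathsf SP_2=M^\sigma P_2$, $\mathsf SP_4=M^\varepsilon P_4$, and $\mathsf S$ maps $\mathcal K$ to itself with norm $\lesssim M^{-1/5}$.*

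**Proof.** On $\varphi$, the substitution produces the additional multiplier

$$\pi_\tau=\Big(\frac{1+p/\tau}{1+p}\Big)^{1/2}=\tau^{-1/2}\varpi_\tau^{-1}=\tau^{-1/2}\varpi_\tau\Big(1+\frac{\tau-1}{1+p}\Big),\qquad\varpi_\tau:=\Big(1-\frac{\tau-1}{\tau+p}\Big)^{1/2}. \tag{4.1}$$

Since $\|\frac{\tau-1}{\tau+p}\|=\frac{\tau-1}{\tau-1/2}<1$, the binomial series gives $\|\varpi_\tau\|\leqslant2$ and $\|\pi_\tau\|\leqslant\sqrt2$.

A potential with $m$ legs, $m'\geqslant1$ of which are $\eta$'s, therefore gains the factor $2^{m/2}M^{d-m\Delta}\tau^{1-m'}$. An observable gains $2^{m/2}M^{-m\Delta}$. If $Q=(1+p)^{3/2}a$, then $(1+p)^{-3/2}\mathsf DQ=M^\sigma\pi_\tau^3a(p/\tau,k/M)$. This proves the three bounds. It also proves the contraction for $m\geqslant6$, and for $m=4$ with $m'\geqslant2$. The formulas for $P_2,P_4$ and the invariance of $\mathcal K$ are immediate. Two kinds of terms in $\mathcal K$ remain.

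*Quadratic terms.* Put $v=p/(1+p)$. Dividing twice by $v$ gives

$$a=a_0(k)+v\,a_1(k)+v^2a_2(p,k),\qquad\|a_i\|\lesssim\|a\|.$$

The measures $a_0,a_1$ are even and have total mass zero, because $Q(0,0)=\partial_pQ(0,0)=0$. A second-order Taylor expansion of the kernel of $\chi^2$ gives $\|\chi^2a_i(\cdot/M)\|\lesssim M^{-2}\|a\|$ for $i=0,1$. For the last term we use $\pi_\tau^3\,v(p/\tau)^2=\tau^{-3/2}v^2\varpi_\tau$. The total factor is $\lesssim M^\sigma(M^{-2}+\tau^{-3/2})$.

*Terms $\eta\psi^3$.* Place $\eta$ at the origin and the other legs at $y_i=(t_i,x_i)$. Put $y_i'=(t_i/\tau,x_i/M)$. The image under $\mathsf S$ is $M^\varepsilon\int V_4(0,y)P_y\,\mathrm dy$, where, omitting components,

$$P_y=\int\chi\eta(\xi)\prod_{i=1}^3\chi\pi_\tau\varphi(\xi+y_i')\,\mathrm d\xi.$$

Since the kernel has integral zero, we may replace $P_y$ by $P_y-P_0$. Suppose first that all $|t_i|\leqslant\tau$ and $|x_i|\leqslant M$. By (4.1) and the bound $\|(\mathrm e^{ps}-1)/(1+p)\|\lesssim|s|$ for $|s|\leqslant1$, translation by $y_i'$ changes $\chi\pi_\tau$ by at most $C(\tau^{-1/2}(1+|t_i|)+|x_i|/M)$. Hence

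$$\|P_y-P_0\|\lesssim(\tau^{-1/2}+M^{-1})\,w(0,y).$$

For the other $y$ the same bound follows from $\|P_y\|+\|P_0\|\lesssim w(0,y')$. All the factors obtained are $\lesssim M^{-1/5}$. □

## 4.2 One step

**Definition 4.3.** *The map $\mathcal R_{M,\vartheta}:(Z,\mathcal V)\mapsto(Z',\mathcal V')$ consists of three operations.*

1. *Rescale: $\bar Z=\vartheta Z$ and $\bar{\mathcal V}=\mathsf D\mathcal V$.*
2. *Integrate: $(\tilde Q,\tilde V)=\Pi\,\mathcal I_g\bar{\mathcal V}$, where $g=(\bar Zp+E)^{-1}-(\bar Zp+E_M)^{-1}$. The projection $\Pi$ deletes the monomials without $\eta$. It replaces the quadratic part by $\frac12\langle\Phi,\tilde Q\Phi\rangle$, where $\tilde Q$ is the $\eta\psi$ kernel.*
3. *Normalize: apply (3.6) with $G=(\bar Zp+E)^{-1}$ and $\zeta=\partial_p\tilde Q(0,0)/(1-2\tilde Q(0,0))$, then compose with $\chi$.*

*The associated map on observables is $\mathcal TO=(\mathcal I_g'(\bar{\mathcal V})\mathsf DO)\circ A\chi$. The initial map $\iota(Z,\nu,\lambda)$ is operation 3 applied to $\bar Z=Z$ and $\Pi\,\mathcal I_{\chi^2G}\,\mathcal U$, where $\mathcal U=\int\eta\cdot U'(\psi)$.*

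Since $E(0)=1$, the choice of $\zeta$ gives $\partial_pQ'(0,0)=0$. We will see in Section 5.1 that $\Pi$ discards nothing from the potentials generated by (2.1).

**Proposition 4.4.** *There is $r>0$ such that, for $L$ large and $H\geqslant C_L$, the map $\mathcal R_{M,\vartheta}$ is holomorphic from $\{|Z-1|<\frac14,\ \|\mathcal V\|<r\}$ to $\mathbb C\times\mathcal B$, and*

$$H^2|Z'-\vartheta Z|+\|\mathcal V'-\mathsf S\mathcal V\|\leqslant C_LH^{-1}\|\mathcal V\|. \tag{4.2}$$

*The same holds for $\iota$, with $\mathcal V=\nu P_2+\lambda P_4$ and with $(\vartheta,\mathsf S)$ replaced by the identity. The operator $\mathcal T$ is holomorphic in $(Z,\mathcal V)$, and*

$$\mathcal T1=1,\qquad\|\mathcal TO\|_{H/2}\leqslant\tfrac12\|O\|_{H/2}\quad\text{if }O(0)=0. \tag{4.3}$$

*These maps preserve reality. At each fixed argument they are continuous in $(\varepsilon,\vartheta)$.*

**Proof.** Take $c=16\|\chi\|$ in Lemma 4.2, and choose $r$ so that $\|\bar V\|_{cH}\leqslant\frac12$. The covariance

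$$g=\frac{E_M-E}{(\bar Zp+E)(\bar Zp+E_M)}$$

is regular of size at most $C_L$. The same is true with $E$ replaced by any convex combination of $E$ and $E_M$, and we choose the constants to cover these cases too.

We have $\|B-1\|\leqslant C_LH^{-2}\|\mathcal V\|$. Lemma 3.2 with $R=cH/4$ gives $\|\mathcal I_{gB}\bar V-\bar V\|_{cH/4}\leqslant C_LH^{-1}\|\mathcal V\|$. The projection $\Pi$ is bounded, because an integrable $\eta\varphi$ kernel defines an element of $(1+p)^{1/2}\mathcal A^1\subset\mathcal Q$. Consequently

$$H^2\|\tilde Q-\bar Q\|_{\mathcal Q}+\|\tilde V-\bar V\|_{cH/8}\leqslant C_LH^{-1}\|\mathcal V\|.$$

Since $\partial_p\bar Q(0,0)=0$, the same bound holds for $H^2|\zeta|$. Now $\|A\chi-\chi\|\lesssim|\zeta|$ and $p\chi\in\mathcal Q$, which gives (4.2). In the same way, $\|\mathcal TO\|_{H/2}\leqslant2\|\mathsf DO\|_{cH/2}$, which gives (4.3) for large $L$.

For $\iota$ we use the last part of Lemma 3.2. The resulting kernels become absolutely continuous once they are composed with $\chi$ and expressed through $\varphi$. Indeed, all legs are smeared in space and the $\varphi$ legs are smeared in time. Distinct $\eta$ legs belong to distinct vertices, which are joined by tree contractions with integrable kernels.

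For continuity, note that $g$ and $\pi_\tau$ are norm continuous in the parameters, and that contracting dilations are strongly continuous on weighted $L^1$. □

## 4.3 The fixed point

Give $\mathbb C\times\mathcal B$ the norm $|Z|+\|\mathcal V\|$. Fix $L$ so large that also $\|\mathsf S|_{\mathcal K}\|\leqslant\frac14$. By (4.2) and the Cauchy estimates,

$$\mathcal R:=\mathcal R_{L,\vartheta}=(\vartheta,\mathsf S)+\mathcal N,$$

where $\mathcal N$ has Lipschitz constant $\delta\leqslant C_L/H$ on the domain with halved radii. We fix $H$ so that $\delta$ is small. From now on constants may depend on $L$ and $H$.

The operator $1-\mathsf S$ has a bounded inverse on $\mathbb CP_2\oplus\mathcal K$. By contraction, for each small complex $\lambda$ there is a unique small $\mathcal V(\lambda)$ with coupling $\lambda$ whose components $\nu$ and $K$ are preserved by $\mathcal R(1,\cdot)$. It is holomorphic in $\lambda$ and jointly continuous in $(\lambda,\varepsilon,\vartheta)$.

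The kernel of $g$ vanishes for $t\leqslant0$, so the only self-contraction of $P_4$ is a multiple of $P_2$. Thus, to first order, $\mathcal R$ and $\iota$ preserve the span of $P_2,P_4$ and produce no $\zeta$. It follows that $\mathcal V(\lambda)=\lambda(P_4+c_1P_2)+O(\lambda^2)$ and

$$\mathcal R(1,\mathcal V(\lambda))=\Big(\vartheta+\gamma\lambda^2,\ \mathcal V(\lambda)+\big((L^\varepsilon-1)\lambda-\beta\lambda^2\big)P_4\Big). \tag{4.4}$$

Here $\beta,\gamma$ are holomorphic in $\lambda$ and jointly continuous. The next lemma is proved in Appendix A.

**Lemma 4.5.** *At $(\lambda,\varepsilon,\vartheta)=(0,0,1)$ we have $\beta=(8-N)\mathsf k_d\log L$ and $\gamma=(2-N)\,d\,\mathsf b_d\log L$.*

**Theorem 4.6.** *For small $\varepsilon\neq0$ there are real $Z_c,\nu_c,\lambda_c,z$, with the asymptotics of Theorem 2.1, such that the following holds for $\vartheta=L^{\sigma-z}$. The map $\mathcal R$ has a fixed point $x_*=(1,\mathcal V(\lambda_*))$ with $\lambda_*=\lambda_c+O(\varepsilon^2)$, and*

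$$\|\mathcal R^n\iota(Z_c,\nu_c,\lambda_c)-x_*\|\lesssim\varepsilon^22^{-n}. \tag{4.5}$$

*It is the only fixed point with $Z=1$ and $\lambda\neq0$ in a neighbourhood of $(1,0)$ independent of $\varepsilon$.*

**Proof.** By Lemma 4.5, $\beta$ stays away from zero. The continuous map

$$(\lambda,\vartheta)\mapsto\big((L^\varepsilon-1)/\beta,\ 1-\gamma\lambda^2\big)$$

preserves a real rectangle $|\lambda|\leqslant C|\varepsilon|$, $|\vartheta-1|\leqslant C'\varepsilon^2$. Brouwer's theorem and (4.4) give $x_*$. Lemma 4.5 gives the expansions (2.2) for $\lambda_*$ and for $z=\sigma-\log_L\vartheta$. Uniqueness holds because $\lambda\mapsto\lambda\beta$ is injective near zero.

Write $x=(y,K)$, where $y$ collects the components $Z,\nu P_2,\lambda P_4$. Near $(1,0)$, the image of $\iota$ is a graph $K=\kappa(y)$ with Lipschitz constant $O(\delta)$. The first-order computation above gives $\kappa(y_*)=O(\varepsilon^2)$ and $K_*=O(\varepsilon^2)$.

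Put $\mathsf S_1=\operatorname{diag}(\vartheta,L^\sigma,L^\varepsilon)$ and $r_n=\mathcal N(x_n)-\mathcal N(x_*)$. A sequence $(x_n)$ is an orbit starting on the graph if and only if

$$y_n-y_*=\mathsf S_1^{-1}(y_{n+1}-y_*-r_n^y),\qquad K_{n+1}-K_*=\mathsf S(K_n-K_*)+r_n^K,\qquad K_0=\kappa(y_0).$$

We have $\|\mathsf S_1^{-1}\|\leqslant\frac87$ and $\|\mathsf S|_{\mathcal K}\|\leqslant\frac14$. The right-hand sides therefore define a contraction of ratio $\frac47+O(\delta)$ on real sequences, for the norm $\sup_n2^n\max(\|y_n-y_*\|,\|K_n-K_*\|)$. It moves the constant sequence $x_*$ by $O(\varepsilon^2)$. This proves (4.5). The bare parameters $\iota^{-1}(x_0)$ have the stated form, since $\iota$ changes $Z$ and $\lambda$ only at second order. □

# 5 Removal of the cutoffs

We first show that the renormalization map computes the moments of (2.1). We then pass to the limit.

## 5.1 Finite volume

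Consider a finite or infinite sequence

$$x_0=\iota(Z_c,\nu_c,\lambda_c),\qquad x_{n+1}=\mathcal R_{M_n,\vartheta_n}x_n,$$

which stays within $O(\varepsilon)$ of $(1,0)$. Write $x_n=(Z_n,\mathcal V_n)$ and $G_n=(Z_np+E)^{-1}$.

Given $\ell_0\geqslant1$, put $\ell_{n+1}=\ell_n/M_n$. Define potentials $\mathcal V_n^{\mathbb T}$ on $\mathbb T_{\ell_n}$ by the operations of Definition 4.3, using the numbers $\zeta$ of the infinite-volume sequence. No condition on $\partial_pQ$ is imposed on the torus. Let $W_n^{\mathcal E}$ be the generating functional of the equation obtained from the parameters $(1,\ell_0,Z_c,\nu_c,\lambda_c)$ by the first $n$ rescalings (2.3).

**Proposition 5.1.** *Let $\varepsilon$ be small and $\ell_n\geqslant L^{-2}$. Then $\mathcal V_n^{\mathbb T}$ is well defined, and*

$$\|\mathcal V_n^{\mathbb T}-\mathcal V_n^{\ell_n}\|\lesssim|\varepsilon|\,\ell_n^{-4}. \tag{5.1}$$

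*Let $e$ be small, and let $e$ and $J$ be supported in $|k|\leqslant2$. Then $\Xi\neq0$ for the dispersion $E+e$, and $W_n^{E+e}[J]$ equals the functional $\mathbb W_e[J]$ of $(G_n,\mathcal V_n^{\mathbb T})$. If $n\geqslant1$, then for all $J$*

$$W_n^E[\chi J]=\tfrac12\langle\chi J,G_n\chi J\rangle-\mathcal V_n^{\mathbb T}(G_nJ). \tag{5.2}$$

**Proof.** The estimates of Proposition 4.4 apply on the torus with the prescribed $\zeta=O(\varepsilon)$. In particular (4.3) holds there. By the Cauchy estimates, the torus step has Lipschitz constant at most $CM_n^\sigma\leqslant M_n^3$ on the ball of radius $r/2$.

Only the integration fails to commute with antiperiodization. By (3.3), the left side $d_n$ of (5.1) satisfies

$$d_0\lesssim|\varepsilon|\ell_0^{-4},\qquad d_{n+1}\leqslant M_n^3d_n+C|\varepsilon|\ell_{n+1}^{-4}.$$

Thus $\ell_{n+1}^4d_{n+1}\leqslant L^{-1}\ell_n^4d_n+C|\varepsilon|$. This proves (5.1) inductively and keeps the torus potentials in the ball. We prove the representation by induction as well.

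*Initial step.* Replace $U$ by $uU$, and put $G_e=(Z_cp+E+e)^{-1}$. For small $u$, Picard iteration on the whole time axis converges in operator norm. For $h=0$ it gives an adapted stationary solution. Its law is $\mu$, because zero is a simple eigenvalue of $\mathcal L$ at $u=0$, hence for small $u$.

Insert the Picard series in the moments and apply Wick's rule. In the resulting graphs, the $\eta$ leg of each vertex of $\mathcal U$ is joined by $G_e$ to a $\psi$ leg or to $j$, and there are no oriented cycles. The other $\psi$ legs are paired by $G_e^\sharp$ or joined to $h$. Graphs with an oriented cycle vanish anyway, since $G_e(t)=0$ for $t\leqslant0$. Hence

$$W_0^{E+e}[J]=\tfrac12\langle J,G_eJ\rangle-\big(\mathcal I_{\chi^2G_e}(u\,\mathcal U)\big)(\chi G_eJ).$$

By Lemma 3.2 the right side is holomorphic for $u$ near $[0,1]$ and $e$ small. By Lemma 2.3.i the identity extends to this domain. In particular $\partial_u\log\Xi=-\mu(\int U(\chi\psi))$ has no pole on $[0,1]$. Since $\Xi$ is a polynomial and is non-zero at $u=0$, it has no zero there. Set $u=1$. By (3.5), we obtain the representation on $|k|\leqslant2$, before $\Pi$ and the normalization are applied.

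*Inductive step.* Rescaling gives the representation of $W_{n+1}^{E_M+e}$ by $((\bar Zp+E_M)^{-1},\bar{\mathcal V})$ on the band $|k|\leqslant2M$. Take

$$e=u(E-E_M)+e'.$$

By the proof of Proposition 4.4, $\mathbb W_e$ is holomorphic for $u$ near $[0,1]$ and $e'$ small. The identity with $W$ extends as before. The derivative $\partial_u\log\Xi$ is a finite sum of equal-time two-point functions in the band, so again $\Xi\neq0$. At $u=1$, Lemma 3.3.i gives the representation of $W_{n+1}^{E+e'}$ by $G=(\bar Zp+E)^{-1}$ and $\mathcal I_g\bar{\mathcal V}$.

*Projection and normalization.* In both cases $\Pi$ acts trivially on the band. Indeed, $W[(h,0)]=0$ shows that the potential vanishes at $\eta=0$. Its quadratic part is then $\frac12\langle\Phi,\tilde Q\Phi\rangle+\frac12\int\eta\cdot a\eta$ for some $a\in\mathcal A$. This gives $\mathsf C=\mathsf G^\sharp-G\check Ga$. Lemma 2.3.ii forces $pG\check Ga=0$, and so $a=0$ by continuity of its symbol.

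The normalization preserves the representation by Lemma 3.3.ii. Composition with $\chi$ changes nothing on $|k|\leqslant2$. For $n\geqslant1$ it gives (5.2), since $4\leqslant2M$. □

## 5.2 The continuum limit

The moments are generated by the sources $F=(0,j)$ with $j=\sum_{i\leqslant q}\delta_{t_i}\otimes\theta_if_i$, where the $\theta_i$ are auxiliary generators. The following lemma allows us to keep the times sharp.

**Lemma 5.2.** *Let the $\hat f_i$ be supported in $|k|\leqslant2$, and let $\|f_i\|_{L^1}$ be bounded. Let $G=(Zp+E)^{-1}$, with $(Z,\mathcal V)$ in the domain of Proposition 4.4. Then $\|O_F\|_{H/2}$ is bounded, uniformly in the times, on $\mathbb R^d$ and on tori with $\ell\geqslant1$. The observable $O_F$ is holomorphic in $(Z,\mathcal V)$ and continuous in $(t,f)$. Moreover,*

$$\|O_{F^\ell}(Z,\mathcal V^\ell)-O_F(Z,\mathcal V)^\ell\|_{H/2}\to0\qquad(\ell\to\infty),$$

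*uniformly on compact sets of $(t,f)$.*

**Proof.** We have $G^\sharp=2ZG\check G$. In the variables $(\varphi,\eta)$, the components of $GF$ are $(1+p)^{1/2}G^\sharp j$ and $\check Gj$. These are integrable and bounded, and their antiperiodizations are uniformly bounded.

Each term of $V(\Phi+GF)-V(\Phi)$ contains between one and $q$ factors $GF$. We estimate one of them in $L^1$ and the others in $L^\infty$. The number of ways to place them is at most $C_qm^q$, which is absorbed by passing from $H$ to $H/2$.

The terms linear in $\Phi$ that do not come from $V$ are $\int j\cdot(\psi-a\psi-a^\sharp\eta)$, with $a=\chi QG\in(1+p)^{1/2}\mathcal A^1$. Their kernels in $(\varphi,\eta)$ are integrable. For the last one, use $((1+p)a')^\sharp=(a')^\sharp-a'-\check a'$ with $a'\in\mathcal A^1$. The remaining constant is $\frac12\int j\cdot(G-G^2Q)^\sharp j$, whose kernel is bounded and continuous in $(t,k)$ on the band.

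The exponent in (3.7) is nilpotent and the norm is submultiplicative, so the bound follows. Continuity follows from continuity of translations in $L^1$ and dominated convergence. For the last claim, unfold the factor estimated in $L^1$. The other factors converge boundedly and almost everywhere, also along convergent sequences of $(t,f)$. The constant term is a convergent Riemann sum. □

**Proof of Theorem 2.1.** *Step 1: convergence along $\Lambda=L^n$.* Use the orbit of Theorem 4.6 with $\ell_0=L^n\ell$. After $n$ rescalings, the equation is (2.1) with the parameters of the theorem. Suppose first that the $\hat f_i$ are supported in $|k|\leqslant2$.

Let $O_n=O_{F^\ell}(Z_n,\mathcal V_n^{\mathbb T})$, and define $O_m$ for $m>n$ by the torus maps $\mathcal T$. By Lemma 3.3.iii and Proposition 5.1, the triple $(G_m,\mathcal V_m^{\mathbb T},O_m)$ satisfies, for $m=n$,

$$\mathbb O_e[J]=\exp\big(W_m^{E+e}[J+F]-W_m^{E+e}[J]\big).$$

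The continuation in $u$ used in Proposition 5.1, together with Lemma 3.3.i–ii, propagates this identity to larger $m$. Here $F$ is rescaled at each step, and only $e$ and $J$ are required to stay in the band.

Let $m$ be the first index with $\ell_m\leqslant1$. All momenta then satisfy $|k|\geqslant\pi$, so $E=|k|^\sigma$ on them. This shows that $\Xi\neq0$ for the original equation, for any $\ell_0\geqslant1$. It also shows that $O_m(0)=\omega(\exp\int j\cdot\Psi)$.

By (4.3), the non-constant part of the observable is halved at each step. Hence $|O_m(0)-O_{n+s}(0)|\lesssim2^{-s}$ for $n+s\leqslant m$, uniformly in the cutoffs. For fixed $s$, (4.5), (5.1), (3.3) and Lemma 5.2 give

$$O_{n+s}(0)\to(\mathcal T_*^sO_F(x_*))(0)\qquad(n,\ell\to\infty),$$

where $\mathcal T_*$ is the map $\mathcal T$ at $x_*$. Therefore

$$\lim_{n,\ell\to\infty}\omega\Big(\exp\int j\cdot\Psi\Big)=\lim_{s\to\infty}(\mathcal T_*^sO_F(x_*))(0), \tag{5.3}$$

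uniformly on compact sets of $(t,f)$.

Test functions with Fourier support in $|k|\leqslant2L^a$ reduce to this case by (2.3). We obtain a limit $S$ on $\mathcal S_0$ which is continuous and invariant under $(t,f)\mapsto(L^zt,f^L)$. By multilinearity and Lemma 5.2, it obeys $|S|\leqslant C_qL^{aq\Delta}\prod\|f_i\|_{L^1}$. A Littlewood–Paley decomposition extends it to Schwartz functions. The right side of (5.3) is invariant under translations, $O(d)$ and $Sp(N)$.

*Step 2: non-triviality.* Let $\mathsf W(\lambda,\varepsilon,\vartheta)[F]$ be the logarithm of the right side of (5.3), with $x_*$ replaced by $(1,\mathcal V(\lambda))$. By (4.3) the limit is uniform. Hence $\mathsf W$ is holomorphic in $\lambda$ and jointly continuous. At $\lambda=0$ all operations are Gaussian, so $\mathsf W$ is quadratic in $F$. Its quartic part is thus $\lambda$ times a continuous function.

At $(\varepsilon,\vartheta)=(0,1)$, the point $(1,\mathcal V(\lambda))$ is fixed up to $O(\lambda^2)$. To first order in $\lambda$, (3.5) then gives $\log(\mathcal T^sO_F)(0)=\mathbb W_e[F]$ with $E+e=E_{L^{-s}}$. Choose test functions whose Fourier transforms vanish near zero. For large $s$ this dispersion equals $|k|^\sigma$ on their support. The two-point function at order zero is then $|k|^{-\sigma}\mathrm e^{-|k|^\sigma|t|}$.

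For $j=\delta_0\otimes j_0$, the field $G_eF$ has components $\psi=\mathrm e^{-|t||\nabla|^\sigma}|\nabla|^{-\sigma}j_0$ and $\eta=\mathbf 1_{t<0}\partial_t\psi$. The quartic part at first order is therefore

$$-\lambda P_4(G_eF)=-\frac\lambda4\int\big(|\nabla|^{-\sigma}j_0\cdot|\nabla|^{-\sigma}j_0\big)^2\mathrm dx.$$

This is non-zero for $j_0=(\theta_1,\dots,\theta_N)f$ with $f\neq0$ real and scalar, because $N\geqslant4$. By continuity, for small $\varepsilon\neq0$ the connected four-point function of $S$ is non-zero. Likewise, for some $f,f'$, the two-point function takes different values at time separations $0$ and $1$.

*Step 3: all dilations.* Fix $M\in[L,L^2]$. By (4.2) and the intermediate value theorem, there is $\vartheta'=1+O(\varepsilon)$ such that $\mathcal R'x_*$ has $Z=1$, where $\mathcal R':=\mathcal R_{M,\vartheta'}$.

We claim that $\mathcal R\mathcal R'x_n=\mathcal R'\mathcal Rx_n$. Both points arise from the same rescaled equation. Let $\ell_0\to\infty$ in (5.2) and use (5.1). This shows that they have the same $\mathsf G=\chi^2G-G^2Q$ and the same $V\circ G$. The condition $\partial_pQ(0,0)=0$ gives

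$$Z=-\frac{\partial_p\mathsf G(0,0)}{2\mathsf G(0,0)-1}.$$

So the two points have the same $Z$, and hence the same $Q$ and $V$. This proves the claim.

Letting $n\to\infty$, we see that $\mathcal R'x_*$ is a fixed point of $\mathcal R$. It has $Z=1$ and coupling $M^\varepsilon\lambda_*+O(\varepsilon^2)\neq0$. By Theorem 4.6 it equals $x_*$. Thus $\mathcal R^n\mathcal R'x_0=\mathcal R'x_n$ also converges to $x_*$, and Step 1 applied to this sequence gives the same limit $S$. The two families of equations differ by one rescaling (2.3). Hence $S$ is invariant under $(t,f)\mapsto(\tau't,f^M)$, with $\tau'=M^\sigma/\vartheta'$.

The pairs $(\log M,\log\tau)$ that preserve $S$ form a closed subgroup of $\mathbb R^2$. We have just seen that it projects onto the first coordinate. It contains no non-zero vertical vector: otherwise, by iteration and continuity, the two-point function would be constant in time. The subgroup is therefore a line, and its slope is $z$ by Step 1. This proves ii. and completes iii.

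For general $\Lambda=ML^n$ with $M\in[1,L]$, we have $S_{\Lambda,\ell}(t,f)=S_{L^n,M\ell}(M^zt,f^M)$. The uniformity in (5.3) and ii. now give i.

*Step 4: divergence of the strong solutions.* By Lemma 2.3.iii and Step 2, $(2Z)^{-1/2}\omega(\Psi_1(f)X_1(f'))$ has a non-zero limit, where $Z=Z_c\Lambda^{\sigma-z}\to\infty$. Hölder's inequality for the twisted spaces [DFGG23, Proposition 2.19] gives

$$|\omega(\Psi_1(f)X_1(f'))|\leqslant\|\Psi_1(f)\|_{\mathbb L^1}\|X_1(f')\|_{\mathbb L^\infty}.$$

By [DFGG23, Lemma 3.18], the last norm is at most a constant times the $L^2(\mathbb T_\ell)$ norm of the antiperiodization of $f'$. This is bounded uniformly in the cutoffs, which proves iv. □

# Appendix A Second-order coefficients

In this appendix we prove Lemma 4.5. We take $\varepsilon=0$ and $\vartheta=1$, so that $\sigma=d/2$.

Let $\mathsf A$ be the derivative of $\mathcal R$ at $(1,0)$. It preserves the span of the directions $Z,P_2,P_4$, and on that span it preserves the coordinates $Z$ and $\lambda$. It induces a strict contraction on the quotient. The coordinates $Z$ and $\lambda$ of $\mathsf A^nv$ therefore stay bounded for every $v$.

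By (4.4), these coordinates of $\mathcal R^n(1,\mathcal V(\lambda))$ are $1+n\gamma\lambda^2$ and $\lambda-n\beta\lambda^2$, up to third order. Replacing $\mathcal V(\lambda)$ by its linear part $\lambda\mathcal V_1$, where $\mathcal V_1=P_4+c_1P_2$, changes the second-order coefficients by $O(1)$, uniformly in $n$.

Up to second order, $n$ steps applied to $\lambda\mathcal V_1$ amount to a single step with $M=L^n$, by (3.5). Indeed, graphs without an external $\eta$ contain an oriented cycle and vanish. The changes of $Z$ and of the $\eta\eta$ kernel begin at second order, and at that order they are only rescaled afterwards.

Since $\mathsf A\mathcal V_1=\mathcal V_1$, the self-contractions reproduce $\mathcal V_1$ at each vertex. We must therefore join two vertices $\mathcal V_1$ by lines $g=(p+E)^{-1}-(p+E_M)^{-1}$ and $c=g^\sharp$. These satisfy

$$\hat c(t,k)=\frac{\mathrm e^{-|t|E}}E-\frac{\mathrm e^{-|t|E_M}}{E_M},\qquad g=-\mathbf 1_{t>0}\,\partial_tc.$$

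Graphs with one line contribute $O(1)$ to $\lambda$ and to $Z$. Two lines between $P_2$ and $P_4$ give only a mass term. Two graphs remain.

*Two lines between quartic vertices.* The index contraction is

$$2\operatorname{tr}\big[((\eta\cdot\psi)\mathbb 1+\eta\otimes\psi+\psi\otimes\eta)((\psi\cdot\psi)\mathbb 1+2\psi\otimes\psi)\big]=2(8-N)(\eta\cdot\psi)(\psi\cdot\psi),$$

where $\operatorname{tr}\mathbb 1=-N$. The contribution to the coupling is $\lambda^2$ times

$$-2(8-N)\int g\,c=-(8-N)\int\big(E^{-1}-E_M^{-1}\big)^2\frac{\mathrm dk}{(2\pi)^d}=-(8-N)\mathsf k_d\log M+O(1).$$

*Three lines.* Fully contracting $(\psi\cdot\psi)\mathbb 1+2\psi\otimes\psi$ at two different points gives $6(2-N)c^2\mathbb 1$. The contribution to $\tilde Q$ is $-6(2-N)\lambda^2gc^2$. After an integration by parts in time, the contribution to $Z$ is $\lambda^2$ times

$$6(2-N)\int t\,g\,c^2=2(2-N)\int_0^\infty\!\!\int c^3\,\mathrm dx\,\mathrm dt.$$

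Let $c_m$ have Fourier transform $\mathrm e^{-E_m}/E_m$, with $E_0=|k|^\sigma$. The substitution $t=m^\sigma$ gives

$$\int_0^\infty\!\!\int c^3\,\mathrm dx\,\mathrm dt=\sigma\int_0^\infty\frac{\mathrm dm}m\int(c_m-c_{Mm})^3\,\mathrm dx.$$

By the Hausdorff–Young inequality, $\|c_m-c_0\|_{L^3}\lesssim m^{d/6}$ for $m\leqslant1$, and $\|c_m\|_{L^3}\lesssim m^{-1}$ for $m\geqslant1$. Since $\int c_0^3=\mathsf b_d$, the integral equals $\sigma\mathsf b_d\log M+O(1)$.

Dividing both contributions by $n$ and letting $n\to\infty$ proves Lemma 4.5. □
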